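\documentclass[11pt]{article}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sh}{\mathrm{SH}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\sm}{\mathrm{Sm}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\fil}{\mathrm{Fil}}
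\newcommand{\sli}{\mathrm{slice}}
\newcommand{\Kgl}{\mathrm{KGL}}
\newcommand{\Ggl}{\mathrm{GGL}}
\newcommand{\G}{\mathrm{G}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\spec}{\operatorname{Spec}}
\newcommand{\trd}{\operatorname{trdeg}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\colim}{\varinjlim}
\newcommand{\tQ}{\widetilde{Q}}

\title{The Homotopy Niveau Tower is a Slice Tower\\ over Every Noetherian Scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for any motivic spectrum over any Noetherian scheme, Levine's homotopy coniveau tower, indexed by dimension, computes the slice filtration attached to the \(\delta\)-effective categories of Bondarko-D\'eglise. We also prove that this filtration commutes with exceptional pullback. No prime is inverted, no resolution of singularities is used, and the tower is not sheafified. For the spectrum representing \(\G\)-theory, we obtain a motivic Borel-Moore homology of finite-dimensional Noetherian schemes which is representable, is a module over \(\A^1\)-invariant motivic cohomology, and is computed by the cycle complex. This extends a theorem of Taylor, concerning \(\K\)-theory and schemes of finite type over \(\Z\), and a theorem of Levine, concerning spectra over a perfect field.
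\end{abstract}

\tableofcontents

\section{Introduction}
Bloch's higher Chow groups are built from cycles on \(X \times \Delta^\bullet\) meeting all faces properly \cite{Blo}. Levine imposed the same support condition on an arbitrary cohomology theory. He proved that over a perfect field the resulting \emph{homotopy coniveau tower} is Voevodsky's slice tower \cite{LevHC, VSli}. The proof rests on a localization theorem \cite{BloMov, LevLoc} and on a form of Chow's moving lemma \cite{LevChow}, which Levine established over bases of dimension at most one. D\'eglise-Feld-Jin study the functoriality of the coniveau filtration over excellent bases, and record localization as an open problem there \cite{DFJ}.

Recently, Taylor compared cycles with slices for a separated scheme \(f \colon X \to \spec \Z\) of finite type \cite{Tay}. Taylor filters \(\G(X)\) by applying \(f^!\) to the slice filtration of \(\Kgl_\Z\), shows that the graded pieces are modules over the \(\A^1\)-motivic cohomology of Bachmann-Elmanto-Morrow \cite{BEM}, and identifies them with the Zariski hyperhomology of the Bloch-Levine cycle complex. This theorem has three restrictions: the scheme is of finite type over \(\Z\), the spectrum is \(\Kgl\), and the cycle complex is sheafified.

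This paper removes all three. In place of the slice filtration of a base, we use a filtration of \(\sh(X)\) itself, given by the twists of the \(\delta\)-effective category of Bondarko-D\'eglise \cite{BD}. Their finer results on this category assume a form of resolution of singularities, which outside characteristic zero means inverting primes. We show integrally that the filtration is computed by Levine's tower and commutes with \(f^!\). Taylor's filtration turns out to be the special case of the \(\G\)-theory spectrum, and so acquires a universal property.

\subsection{Summary of results}
A \emph{weak dimension function} on a Noetherian scheme \(X\) is a function \(\delta \colon X \to \Z\) which strictly decreases under proper specialization. One always exists, for instance \(\delta(x) = -\dim \mathcal{O}_{X, x}\). It extends to \(X\)-schemes of finite type by adding transcendence degrees. Let \(\sh(X)_{\leq n}\) be the localizing subcategory generated by the objects
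\[\T^{\otimes m} \otimes g_! \one_Z, \qquad g \colon Z \to X \text{ separated of finite type}, \quad m \in \Z, \quad \delta(Z) \leq n + m.\]
Write \(\fil_n^\delta E \to E\) for the colocalization onto this subcategory, and \(s_n^\delta E = \fil_n^\delta E / \fil_{n-1}^\delta E\). On the geometric side, the \emph{homotopy niveau tower} of \(E\) is
\[N_n E(X) = \Big| \, q \mapsto \colim_W E^W(X \times \Delta^q) \Big|,\]
where \(W\) runs over the closed subsets with \(\delta\big(W \cap (X \times F)\big) \leq n + \dim F\) for all faces \(F\) of \(\Delta^q\).

\begin{theorem}\label{main}
Let \(X\) be a Noetherian scheme with a weak dimension function \(\delta\). Let \(E \in \sh(X)\), let \(n \in \Z\), and let \(f \colon Y \to X\) be separated of finite type.
\begin{enumerate}
\item Comparison to the homotopy niveau tower: there is an equivalence over \(E(X)\), natural in \(E\) and \(n\),
\[\map_{\sh(X)}\big(\one_X, \fil_n^\delta E\big) \simeq N_n E(X).\]
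\item Exceptional pullback: \(f^! \fil_n^\delta E \simeq \fil_n^\delta f^! E\), and hence \(f^! s_n^\delta E \simeq s_n^\delta f^! E\).
\item Pushforward: \(f_*\) sends \(\sh(Y)_{\leq n}\) into \(\sh(X)_{\leq n}\). It commutes with \(\fil_n^\delta\) when \(f\) is quasi-finite.
\item Localization: for a closed embedding \(i \colon Z \to X\) with open complement \(j \colon U \to X\), restriction fits into a fibre sequence
\[N_n(i^! E)(Z) \to N_n E(X) \to N_n(j^* E)(U).\]
\end{enumerate}
\end{theorem}

Applying this to Jin's spectrum \(\Ggl_X\) \cite{Jin} extends the main theorem of \cite{Tay}.

\begin{theorem}\label{main-G}
Let \(X\) be a Noetherian scheme of finite dimension, with a weak dimension function \(\delta\) bounded below by \(\delta_0\). The spectra
\[\Z(n)^\BM(X) = \map_{\sh(X)}\big(\one_X, s_n^\delta \Ggl_X\big)[2n], \quad n \in \Z,\]
lie in \(\mathrm{D}(\Z)\) and have the following properties:
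\begin{enumerate}
\item Functoriality: \(f^! s_n^\delta \Ggl_X \simeq s_n^\delta \Ggl_Y\) for \(f \colon Y \to X\) separated of finite type. There is a pushforward \(\Z(n)^\BM(Y) \to \Z(n)^\BM(X)\) if \(f\) is proper, and a pullback \(\Z(n)^\BM(X) \to \Z(n+d)^\BM(Y)[-2d]\) if \(f\) is smooth of relative dimension \(d\).
\item Descent: \(\Z(n)^\BM\) satisfies Nisnevich descent and localization, and pullback to \(\A^1_X\) is an equivalence.
\item Atiyah-Hirzebruch filtration: \(\G(X)\) has an increasing filtration \(\fil_\star \G(X)\) with graded pieces \(\Z(n)^\BM(X)[-2n]\). We have \(\fil_n \G(X) \simeq \G(X)\) for \(n \geq \delta(X)\), and \(\pi_j \fil_n \G(X) = 0\) for \(j < \delta_0 - n\), so its spectral sequence converges strongly.
\item Module structure: \(\fil_\star \G(X)\) is a filtered module over \(\fil^\star_\A \mathrm{KH}(X)\), inducing an action
\[\Z(j)^\A(X) \otimes \Z(n)^\BM(X) \to \Z(n-j)^\BM(X).\]
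\item Comparison to the cycle complex: with no sheafification, \(\Z(n)^\BM(X)[-2n] \simeq z_n(X, *)\).
\item Comparison over \(\Z\): if \(f \colon X \to \spec \Z\) is separated of finite type and \(\delta\) is induced by \(\delta(\mathfrak{p}) = -\mathrm{ht}\, \mathfrak{p}\), then \(\fil_n^\delta \Ggl_X \simeq f^! \fil_\sli^{-n} \Kgl_\Z\). Thus the filtration and the complexes agree with those of \cite{Tay}.
\end{enumerate}
\end{theorem}

Theorem \ref{main} also has consequences for the ordinary slice filtration. The following one holds integrally in every characteristic.

\begin{corollary}\label{cor:dual}
Let \(k\) be a perfect field and \(f \colon Y \to \spec k\) separated of finite type, with \(\dim Y \leq d\). Then \(f_* f^*\) sends \(\sh(k)^\eff(j)\) into \(\sh(k)^\eff(j-d)\). In particular, if \(Y\) is smooth, then \(\underline{\mathrm{Hom}}\big(M_k(Y), \T^{\otimes d}\big)\) is effective.
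\end{corollary}

The geometric input is the toric subdivision of cubes introduced by Bloch \cite{BloMov} and developed by Levine \cite{LevLoc}. We use it to prove a different statement: closed supports may be replaced by \emph{constructible} supports. After this replacement the tower can be evaluated directly on generators, so Chow's moving lemma is not needed. Two further ideas are borrowed. Translation by a generic vector goes back to \cite{Blo}, and transfers along monic polynomials come from the theory of framed correspondences \cite[Appendix B]{EHKSY}.

\subsection{Notation and conventions}
All schemes are Noetherian, and unadorned products are over \(\Z\). We write \(\sm_X\) for the category of smooth separated \(X\)-schemes of finite type, and \(\map\) for mapping spectra. The faces of \(\Delta^q = \spec \Z[t_0, \dots, t_q]/(\sum t_i - 1)\) include \(\Delta^q\) itself, and \(\dim F\) is the dimension of a face relative to \(\Z\).

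For a presheaf of spectra \(\cF\) and a closed subset \(W \subset S\), we write \(\cF^W(S)\) for the fibre of \(\cF(S) \to \cF(S - W)\). A morphism of simplicial spectra which is a quasi-isomorphism on each simplicial Abelian group \(\pi_t\) induces an equivalence on realizations. This follows from the skeletal spectral sequence, which converges without connectivity hypotheses.

\subsection{Outline}
\begin{enumerate}
\item[\S\ref{prelim}] We recall what we need about motivic spectra, prove the formal properties of \(\fil_\star^\delta\), and fix notation for the tower and the cycle complex.
\item[\S\ref{G-fil}] We deduce Theorem \ref{main-G} from Theorem \ref{main}. The later sections do not depend on this one.
\item[\S\ref{comp-A}] We prove that, after adjoining generic parameters, closed and constructible supports give the same tower.
\item[\S\ref{comp-B}] We compute the tower on the generators of \(\sh(X)_{\leq n}\), remove the parameters, and finish the proof of Theorem \ref{main}.
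\end{enumerate}

\section{Preliminaries}\label{prelim}
In this section, we introduce the two filtrations to be compared.

\subsection{Motivic spectra}
We use the six functor formalism on \(\sh\) \cite{Ayo}, in the generality of \cite[Appendix C]{Hoy}. It includes base change, the localization sequences, and the equivalences \(p^! \simeq \mathrm{Th}(T_p) \otimes p^*\) and \(p_\sharp \simeq p_!(\mathrm{Th}(T_p) \otimes -)\) for smooth \(p\). Write \(\T\) for the Tate motive and \(M_X(Y)\) for the motive of \(Y \in \sm_X\). The objects \(\T^{\otimes m} \otimes M_X(Y)\) are compact generators of \(\sh(X)\). Those with \(m \geq j\) generate \(\sh(X)^\eff(j)\), which defines the slice filtration \(\fil_\sli^\star\) and the slices \(s^j\).

A motivic spectrum \(E\) gives a presheaf \(E(Y) = \map(M_X(Y), E)\), and this assignment preserves colimits. For \(Z \subset Y\) closed, let \(M_X^Z(Y)\) be the cofibre of \(M_X(Y - Z) \to M_X(Y)\). If \(U \subset X\) is open and \(Z \subset \A^d_U\) is closed, with structure morphism \(g \colon Z \to X\), then
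\begin{equation}\label{eq:thom}
M_X^Z(\A^d_U) \simeq \T^{\otimes d} \otimes g_! \one_Z.
\end{equation}

\begin{remark}[Stabilization]
Let \(h(Y)\) be the presheaf of spectra \(\Sigma^\infty_+ \mathrm{Hom}_X(-, Y)\) on \(\sm_X\), and put \(h^Z(Y) = h(Y)/h(Y - Z)\). Let \(L\) be the localization onto \(\A^1\)-invariant Nisnevich sheaves. It commutes with restriction along smooth morphisms. Put \(\Omega_\T^l \cF(S) = \cF^{S \times 0}(S \times \A^l)\). Since \(\T\) is compact and symmetric, \(\sh(X)\) is a category of \(\T\)-spectra \cite[Corollary 2.22]{Rob}, and the presheaf given by \(\T^{\otimes -e} \otimes M_X^Z(Y)\) is
\begin{equation}\label{eq:stab}
\colim_{k \gg 0} \, \Omega_\T^{k+e} L\, h^{Z \times 0}(Y \times \A^k).
\end{equation}
\end{remark}

\subsection{Dimension functions and \(\delta\)-slices}
Fix \((X, \delta)\). For a point \(y\) of a finite type \(X\)-scheme, lying over \(x\), put \(\delta(y) = \delta(x) + \trd(\kappa(y)/\kappa(x))\). For a subset \(W\), let \(\delta(W)\) be the maximum of \(\delta\) on \(W\), with \(\delta(\varnothing) = -\infty\). Closures carry the reduced structure. If \(y\) specializes to \(y'\), then
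\begin{equation}\label{eq:dim}
\dim \mathcal{O}_{\overline{\{y\}}, y'} \leq \delta(y) - \delta(y').
\end{equation}
On \(X\) this is immediate, and the general case follows by the dimension inequality \cite[Theorem 15.5]{Mat}. So the extension of \(\delta\) is again a weak dimension function.

\begin{lemma}[Formal properties, cf.\ \cite{BD}]\label{lemm:formal}
Let \(f \colon Y \to X\) be separated of finite type.
\begin{enumerate}
\item \(\sh(X)_{\leq n}\) is generated by the compact objects \(\T^{\otimes -e} \otimes M_X^Z(\A^d_U)\), with \(U \subset X\) open and \(\delta(Z) \leq n + d - e\).
\item \(f_!\) sends \(\sh(Y)_{\leq n}\) into \(\sh(X)_{\leq n}\). If the fibres of \(f\) have dimension at most \(d\), then \(f^*\) sends \(\sh(X)_{\leq n}\) into \(\sh(Y)_{\leq n+d}\).
\item \(\T^{\otimes j} \otimes \fil_n^\delta E \simeq \fil_{n-j}^\delta(\T^{\otimes j} \otimes E)\). If \(f\) is smooth of relative dimension \(d\), then \(f^* \fil_n^\delta \simeq \fil_{n+d}^\delta f^*\).
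\item \(\sh(X)^\eff(j) \otimes \sh(X)_{\leq n} \subset \sh(X)_{\leq n-j}\).
\item For a perfect field \(k\) with \(\delta = 0\), we have \(\sh(k)_{\leq n} = \sh(k)^\eff(-n)\).
\end{enumerate}
\end{lemma}

\begin{proof}
By localization, the scheme \(Z\) in a generator may be replaced by the strata of any finite stratification. Choosing affine strata and using \eqref{eq:thom} gives (1). Part (2) follows from base change.

An exact functor which preserves both the subcategories \(\sh_{\leq n}\) and their right orthogonals commutes with \(\fil_n^\delta\), and likewise with a shift of index. This applies to \(\T^{\otimes j} \otimes -\). For smooth \(f\), choosing strata on which \(T_f\) is trivial shows that \(f_\sharp\) sends \(\sh(Y)_{\leq n+d}\) into \(\sh(X)_{\leq n}\). So \(f^*\) preserves the right orthogonals, proving (3). Since \(M_X(Y) \otimes E \simeq f_\sharp f^* E\), we also get (4).

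For (5), one inclusion follows from (4). For the other, we may take \(Z\) smooth and connected with trivial tangent bundle, and then \(\T^{\otimes m} \otimes g_! \one_Z \simeq \T^{\otimes (m - \dim Z)} \otimes M_k(Z)\).
\end{proof}

\subsection{The homotopy niveau tower and the cycle complex}

\begin{definition}[Good supports]
A closed subset \(W \subset X \times \Delta^q\) is \emph{\(n\)-good} if \(\delta\big(W \cap (X \times F)\big) \leq n + \dim F\) for every face \(F\). For a presheaf of spectra \(\cF\) on \(\sm_X\), put
\[N_n \cF(X, q) = \colim_W \cF^W(X \times \Delta^q), \qquad Q_n \cF(X, q) = \colim_W \cF(X \times \Delta^q - W),\]
with \(W\) running over the closed \(n\)-good subsets. These are simplicial spectra, and we write \(N_n \cF(X)\) and \(Q_n \cF(X)\) for their realizations. For \(Y \in \sm_X\), we define \(Q_n \cF(Y)\) by restricting \(\cF\) to \(\sm_Y\).
\end{definition}

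For \(E \in \sh(X)\), \(\A^1\)-invariance gives a cofibre sequence
\begin{equation}\label{eq:NQ}
N_n E(X) \to E(X) \to Q_n E(X).
\end{equation}
If \(W\) is \(n\)-good, then \(M_X^W(X \times \Delta^q) \in \sh(X)_{\leq n}\) by \eqref{eq:thom}. Hence
\begin{equation}\label{eq:easy}
N_n(\fil_n^\delta E)(X, \bullet) \to N_n E(X, \bullet) \quad \text{is a levelwise equivalence.}
\end{equation}

\begin{construction}[The cycle complex]
Let \(z_n(X, q)\) be the free Abelian group on the integral \(n\)-good closed subschemes \(W \subset X \times \Delta^q\) with \(\delta(W) = n+q\). A coface or codegeneracy \(\alpha \colon \Delta^{q'} \to \Delta^q\) acts by
\[\alpha^*[W] = \sum_{w \in \alpha^{-1}W, \; \delta(w) = n+q'} \mathrm{length}\big(\mathcal{O}_{\alpha^{-1}W, w}\big) \cdot \big[\overline{\{w\}}\big].\]
The simplicial identities will follow from the proof of Proposition \ref{prop:cycles}. The associated complex is \(z_n(X, *)\). In the setting of Theorem \ref{main-G} (6), it is the Bloch-Levine complex, denoted \(z_{n+1}(X, *)\) in \cite{Tay}.
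\end{construction}

\section{Filtration on G-Theory}\label{G-fil}
In this section, we assume Theorem \ref{main} and prove Theorem \ref{main-G}. We use the following results.

\begin{theorem}[Jin \cite{Jin}]\label{thm:jin}
There is a \(\Kgl_X\)-module \(\Ggl_X \in \sh(X)\) representing \(\G\)-theory on \(\sm_X\), with its derived pullbacks. It agrees with \(\Kgl_X\) for regular \(X\), and commutes with smooth pullback. For \(f \colon Y \to X\) separated of finite type there is an equivalence \(\Ggl_Y \simeq f^! \Ggl_X\), which for proper \(f\) is adjoint to pushforward in \(\G\)-theory.
\end{theorem}

\begin{theorem}[Zeroth slices]\label{thm:zero}
\leavevmode
\begin{enumerate}
\item (Levine \cite{LevHC}.) If \(Y\) is smooth and connected over a perfect field, then \((s^0 \Kgl)(Y) \simeq \Z\), generated by the unit.
\item (Spitzweck \cite{Spi}, Frankland-Spitzweck \cite[Proposition 8.3]{FrSp}.) For \(i_p \colon \spec \mathbb{F}_p \to \spec \Z\), we have \(i_p^! s^0 \Kgl_\Z \simeq \T^{\otimes -1} \otimes s^0 \Kgl_{\mathbb{F}_p}\).
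\end{enumerate}
\end{theorem}

The second part is used only for Theorem \ref{main-G} (6).

\subsection{The graded pieces}
By Theorem \ref{main} (1) and \eqref{eq:NQ}, there is an equivalence under \(E(X)\),
\begin{equation}\label{eq:quot}
(E/\fil_n^\delta E)(X) \simeq Q_n E(X).
\end{equation}

\begin{lemma}[Top dimension]\label{lemm:top}
Let \(W\) be a scheme with a weak dimension function, and suppose \(\delta(W) \leq d\). Then \(Q_{d-1}\G(W)\) is the discrete group \(\bigoplus_{\delta(w) = d} \Z\). The map from \(\G_0(W)\) sends a coherent sheaf to its lengths at the points \(w\), and is therefore surjective.
\end{lemma}

\begin{proof}
The points \(w\) with \(\delta(w) = d\) are generic points of \(W\). A closed subset of \(W \times \Delta^q\) is \((d-1)\)-good exactly when it avoids the vertices of each \(\Delta^q_{\kappa(w)}\). Write \(\widehat{\Delta}^q_k\) for the semi-localization of \(\Delta^q_k\) at its vertices. Continuity and d\'evissage give
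\[Q_{d-1}\G(W) \simeq \bigoplus_w \big|\K\big(\widehat{\Delta}^\bullet_{\kappa(w)}\big)\big|,\]
and the map from \(\G(W)\) factors through \(\bigoplus_w \G(\mathcal{O}_{W, w}) \simeq \bigoplus_w \K(\kappa(w))\).

It remains to see that \(|\K(\widehat{\Delta}^\bullet_k)| \simeq \Z\), generated by the unit, for every field \(k\). By continuity, we may assume that \(k\) is the function field of a smooth connected variety \(Y\) over the prime field. The formula just proved, \eqref{eq:quot}, and Lemma \ref{lemm:formal} (3) and (5) give
\[|\K(\widehat{\Delta}^\bullet_k)| \simeq Q_{\dim Y - 1}\K(Y) \simeq (\Kgl/\fil^1_\sli \Kgl)(Y) \simeq (s^0 \Kgl)(Y) \simeq \Z. \qedhere\]
\end{proof}

As in \cite{Tay}, we read off the simplicial structure from \(\G_0\).

\begin{proposition}[Comparison to cycles]\label{prop:cycles}
There is an equivalence \((s_n^\delta \Ggl_X)(X) \simeq z_n(X, *)\).
\end{proposition}

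\begin{proof}
Put \(C = \Ggl_X/\fil_{n-1}^\delta \Ggl_X\). Then \(\fil_n^\delta C \simeq s_n^\delta \Ggl_X\), so the left side is \(N_n C(X)\). Let \(W \subset X \times \Delta^q\) be closed and \(n\)-good. Lemma \ref{lemm:formal} (3), Theorem \ref{main} (2), Theorem \ref{thm:jin} and \eqref{eq:quot} identify
\[\Ggl_X^W(X \times \Delta^q) \to C^W(X \times \Delta^q) \qquad \text{with} \qquad \G(W) \to Q_{n+q-1}\G(W).\]
By Lemma \ref{lemm:top}, \(N_n C(X, q)\) is thus the discrete group \(z_n(X, q)\), and the cycle map \(\colim_W \G_0(W) \to z_n(X, q)\) is surjective and simplicial.

So a simplicial operator \(\alpha\) sends a generator \([W]\) to the cycle of the derived pullback of \(\mathcal{O}_W\). A codegeneracy is flat. A coface is a Cartier divisor which does not contain the integral scheme \(W\). In both cases the derived pullback is \(\mathcal{O}_{\alpha^{-1}W}\), as required.
\end{proof}

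\subsection{Convergence and the action of K-theory}

\begin{proof}[Proof of Theorem \ref{main-G}]
The first claim of (1) follows from Theorems \ref{main} (2) and \ref{thm:jin}. Proper pushforward is induced by the counit \(f_* f^! \to \mathrm{id}\). Smooth pullback, Nisnevich descent and homotopy invariance follow from Lemma \ref{lemm:formal} (3). Localization follows from the sequence \(i_* i^! \to \mathrm{id} \to j_* j^*\). This proves (1) and (2).

Put \(\fil_n \G(X) = (\fil_n^\delta \Ggl_X)(X) \simeq N_n \G(X)\). If \(n \geq \delta(X)\), then \(\one_X \in \sh(X)_{\leq n}\), so this is \(\G(X)\). The spectrum \(N_n \G(X, q) = \colim_W \G(W)\) is connective. It vanishes when \(n + q < \delta_0\), since only the empty set is then \(n\)-good. This proves (3).

The filtered objects \(A^\star\) with \(A^j \in \sh(X)^\eff(j)\) form a monoidal subcategory for Day convolution. By Lemma \ref{lemm:formal} (4), it acts on the filtered objects \(E_\star\) with \(E_n \in \sh(X)_{\leq n}\). The right adjoints of the two inclusions are therefore compatibly lax monoidal and lax linear. So \(\fil_\star^\delta \Ggl_X\) is a module over \(\fil_\sli^\star \Kgl_X\). Taking sections and associated gradeds gives (4), since \(\Z(j)^\A(X) = (s^j \Kgl_X)(X)[-2j]\). As \(\Z(\star)^\A\) is a \(\Z\)-algebra \cite{BEM}, the presheaf given by \(s_n^\delta \Ggl_X\) takes values in \(\mathrm{D}(\Z)\). Part (5) is Proposition \ref{prop:cycles}. It is \(\Z\)-linear because the terms of \(N_n(s_n^\delta \Ggl_X)(X, \bullet)\) are discrete.

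For (6), it suffices by Theorem \ref{main} (2) to treat \(X = \spec \Z\). Lemma \ref{lemm:formal} (4) gives \(\fil_\sli^{-n} \Kgl_\Z \in \sh(\Z)_{\leq n}\). The quotient \(\Kgl_\Z/\fil_\sli^{-n} \Kgl_\Z\) is a colimit of extensions of the slices \(s^{-k} \Kgl_\Z\) with \(k > n\). So we must show that these are right orthogonal to the compact generators \(\T^{\otimes m} \otimes g_! \one_Z\) with \(\delta(Z) \leq n+m\). As in \cite[\S 4.2]{Tay}, we may take \(Z\) connected and smooth over \(B = \Z\) or \(B = \mathbb{F}_p\), with trivial tangent bundle. Smooth purity and Theorem \ref{thm:zero} (2) give
\[\map\big(\T^{\otimes m} \otimes g_! \one_Z, s^{-k} \Kgl_\Z\big) \simeq \big(s^{\delta(Z) - m - k} \Kgl_B\big)(Z).\]
This vanishes, because the index is negative and \(M_B(Z)\) is effective.
\end{proof}

\section{Tower Computation A}\label{comp-A}
In this section, we begin the proof of Theorem \ref{main} by comparing closed and constructible supports. We fix \(n\), and say \emph{good} for \(n\)-good.

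\subsection{Admissible morphisms}

\begin{definition}[Strata and good points]
Put \(V = \spec \Z[a, a^{-1}, (1-a)^{-1}]\). A \emph{stratified scheme} is a finite product of schemes from this list:
\begin{enumerate}[(i)]
\item \(V\), with a single stratum;
\item \(\Delta^q\), stratified by its open faces;
\item \(\square = \A^1\), with strata \(0\), \(1\) and \(V\);
\item a toric scheme over \(\Z\), stratified by its orbits.
\end{enumerate}
A \emph{face} is the closure of a stratum. For a point \(p\) of a stratified scheme \(P\), let \(d(p)\) be the relative dimension over \(\Z\) of its stratum. A point \(y \in X \times P\) lying over \(p\) is \emph{good} if \(\delta(y) \leq n + d(p)\), and a subset is good if all its points are. A morphism \(\phi \colon P' \to P\) is \emph{admissible} if
\[\trd\big(\kappa(p')/\kappa(\phi p')\big) \leq d(p') - d(\phi p') \quad \text{for all } p' \in P'.\]
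\end{definition}

For closed subsets of \(X \times \Delta^q\), this notion of goodness is the previous one. We also write \(\phi\) for \(\mathrm{id}_X \times \phi\).

\begin{lemma}[Criteria for admissibility]\label{lemm:adm}
\leavevmode
\begin{enumerate}
\item Admissible morphisms are closed under composition, and pull back good subsets to good subsets.
\item A morphism sending each stratum flatly to a face is admissible. This applies to the cofaces and codegeneracies of \(V^r \times \Delta^\bullet\), to projections forgetting a factor \(V\), and to toric morphisms which are surjective on the tori.
\item A morphism \(V^r \times P' \to P\) is admissible if, for each \(t \in P'\), it sends \(V^r_{\kappa(t)}\) flatly to a face of \(P_{\kappa(t)}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Closure under composition is clear. If \(y' \mapsto y\) lies over \(p' \mapsto p\), then \(\kappa(y')\) is generated by \(\kappa(y)\) and \(\kappa(p')\). Hence \(\delta(y') - \delta(y) \leq \trd(\kappa(p')/\kappa(p))\), which gives (1).

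Let \(c(p)\) be \(d(p)\) minus the absolute transcendence degree of \(\kappa(p)\). Admissibility says that \(c(\phi p') \leq c(p')\). Working in the fibres over \(\spec \Z\), the number \(c(p)\) is the codimension of \(p\) in its stratum, and it is at most the codimension of \(p\) in any face containing \(p\). Under a flat morphism, the image of a point has no larger codimension than the point. This proves (2). It also proves (3), since there \(c(p')\) is at least the codimension of \(p'\) in \(V^r_{\kappa(t)}\).
\end{proof}

\subsection{Toric closures}
For a rational polyhedral subdivision \(\Sigma\) of \(\R^q_{\geq 0}\), let \(\pi \colon P_\Sigma \to \A^q\) be the associated toric modification, with orbits \(O_\sigma\) for \(\sigma \in \Sigma\). The next lemma takes the place of Hironaka's polyhedra game in \cite{BloMov, LevLoc}. For \(X\) the spectrum of a field, it is familiar from tropical compactifications \cite{Tev}.

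\begin{lemma}[Closures from the torus]\label{lemm:torus}
Let \(Z \subset X \times \Gm^q\) be closed, with \(\delta(Z) \leq n+q\). Then its closure \(Z_\Sigma\) in \(X \times P_\Sigma\) is good for all sufficiently fine \(\Sigma\).
\end{lemma}

\begin{proof}
We may assume that \(Z\) is integral. Call \(\sigma \in \Sigma\) \emph{bad} if \(Z_\Sigma \cap (X \times O_\sigma)\) is not good. If \(\Sigma'\) refines \(\Sigma\), then \(P_{\Sigma'} \to P_\Sigma\) is admissible and sends \(Z_{\Sigma'}\) into \(Z_\Sigma\). So the smallest cone of \(\Sigma\) containing a bad cone of \(\Sigma'\) is bad. It therefore suffices to find one subdivision without bad cones.

Suppose there is none. The sets of bad cones form a cofiltered system of nonempty finite sets, so we may choose compatible bad cones \(\sigma_\Sigma\). Let \(\Lambda = \Z^q\) be the character lattice. The subgroups \(\sigma_\Sigma^\perp \cap \Lambda\) increase with \(\Sigma\), so they equal a fixed \(\Lambda_0\) for all fine \(\Sigma\). For these \(\Sigma\), the transition maps identify all the orbits \(O_{\sigma_\Sigma}\) with \(O = \spec \Z[\Lambda_0]\). The closed subsets \(Z_\Sigma \cap (X \times O)\) decrease, so they stabilize. Hence they have a common point \(z\) with
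\[\delta(z) > n + \rk \Lambda_0.\]

The local rings \(R_\Sigma = \mathcal{O}_{Z_\Sigma, z}\) lie in the function field of \(Z\) and are directed under domination. Choose a valuation \(v\) of that field dominating their union. Let \(\chi \in \Lambda - \Lambda_0\). For \(\Sigma\) fine enough, \(\chi\) does not change sign on \(\sigma_\Sigma\), and it is not zero there. So one of the monomials \(t^{\pm\chi}\) lies in the maximal ideal of \(R_\Sigma\), and \(v(t^\chi) \neq 0\). Thus the value group of \(v\) has rational rank at least \(q - \rk \Lambda_0\).

By Abhyankar's inequality \cite[Theorem 1]{Abh}, a valuation of the fraction field of a Noetherian local domain which dominates it has rational rank at most its dimension. With \eqref{eq:dim}, this gives
\[q - \rk \Lambda_0 \leq \dim R_\Sigma \leq \delta(Z) - \delta(z) < q - \rk \Lambda_0,\]
a contradiction.
\end{proof}

\begin{proposition}[Closures of constructible sets]\label{prop:toric}
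Let \(W \subset X \times \A^q\) be constructible and good for the orbit stratification. Then there is a smooth subdivision \(\Sigma\) such that \(\pi^{-1}(W)\) lies in a closed good subset of \(X \times P_\Sigma\).
\end{proposition}

\begin{proof}
For \(I \subset \{1, \dots, q\}\), let \(O_I \subset \A^q\) be the orbit on which exactly the coordinates in \(I\) are nonzero. The projection \(\A^q \to \A^I\) identifies it with \(\Gm^I\). Let \(Z_I\) be the closure of \(W \cap (X \times O_I)\) in \(X \times \Gm^I\). A constructible set contains the generic points of its closure, so \(\delta(Z_I) \leq n + |I|\). By Lemma \ref{lemm:torus}, there is a toric modification \(P_I \to \A^I\) in which \(Z_I\) has good closure \(\overline{Z}_I\).

Choose a smooth \(\Sigma\) so fine that each projection lifts to a toric morphism \(\rho_I \colon P_\Sigma \to P_I\) \cite[\S 2.6]{Ful}. These morphisms are admissible, so \(\bigcup_I \rho_I^{-1}(\overline{Z}_I)\) is closed and good. It contains \(\pi^{-1}(W)\), because \(P_I \to \A^I\) is an isomorphism over \(\Gm^I\).
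\end{proof}

\subsection{Subdivision}

\begin{definition}[Pairs]
Let \(\mathrm{Pair}_X\) be the category of pairs \((S, W)\), with \(S \in \sm_X\) and \(W\) an arbitrary subset of \(S\). A morphism \((S', W') \to (S, W)\) is an \(X\)-morphism \(g \colon S' \to S\) with \(g^{-1}(W) \subset W'\). Put \(S_{r,q} = X \times V^r \times \Delta^q\), and let \(S_{r+1,q} \to S_{r,q}\) forget the last factor \(V\).
\end{definition}

\begin{theorem}[Equivalence A]\label{thm:A}
For any presheaf of spectra \(H\) on \(\mathrm{Pair}_X\), the morphism
\[\colim_r \Big| \colim_{W \text{ closed, good}} H(S_{r,\bullet}, W) \Big| \longrightarrow \colim_r \Big| \colim_{W \text{ constructible, good}} H(S_{r,\bullet}, W) \Big|\]
is an equivalence.
\end{theorem}

\begin{proof}
\emph{Step 1: reduction to Abelian groups.} The two inner colimits are contravariant for admissible morphisms between the schemes \(V^r \times \Delta^q\). Let \(A\) be a homotopy group of the cofibre of the map between them, and put \(A_q = \colim_r A(V^r \times \Delta^q)\). It suffices to show that \(A_\bullet\) is acyclic. So let \(\beta \in A_q\) have all faces zero. We show that it is a boundary. Replacing \((X, n)\) by \((X \times V^r, n+r)\), we may assume that \(\beta \in A(\Delta^q)\).

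The class \(\beta\) comes from the cofibre of \(H(S_{0,q}, W_0) \to H(S_{0,q}, W)\), for some good subsets \(W_0 \subset W\) with \(W_0\) closed and \(W\) constructible. Hence, for admissible \(\phi \colon V^r \times \Delta^k \to \Delta^q\),
\begin{equation}\label{eq:kill}
\phi^* \beta = 0 \quad \text{whenever } \phi^{-1}(W) \text{ lies in a closed good subset.}
\end{equation}
If \(q = 0\), the closure of \(W\) is good, so \(\beta = 0\). Assume from now on that \(q \geq 1\).

\medskip
\emph{Step 2: admissible singular simplices.} For a nonempty face \(F\) of \(\Delta^q\), let \(\cK(F)\) be the simplicial set whose \(k\)-simplices are the admissible morphisms \(V^r \times \Delta^k \to F\), in the colimit over \(r\). We claim that \(\cK(F)\) is contractible.

Identify \(F\) with \(\A^e\), and take compatible admissible morphisms from the facets of \(V^r \times \Delta^k\) to \(F\). The simplicial ring \(\mathcal{O}(V^r \times \Delta^\bullet)\) is a contractible Kan complex, so they extend to a morphism \(\psi \colon V^r \times \Delta^k \to \A^e\). Put
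\[\phi(a, b, t) = \psi(a, t) + t_0 \cdots t_k \, b, \qquad (a, b, t) \in V^r \times V^e \times \Delta^k.\]
This has the prescribed boundary and is smooth on the open stratum, so it is admissible. The claim follows.

Let \(\cK = \cK(\Delta^q)\), and let \(\partial\cK\) be the union of the \(\cK(F)\) over the proper faces. Since \(\cK(F) \cap \cK(F') = \cK(F \cap F')\), Mayer-Vietoris shows that the identity simplex induces a homology isomorphism \((\Delta[q], \partial\Delta[q]) \to (\cK, \partial\cK)\). Thus \(H_q(\cK, \partial\cK) = \Z \cdot [\mathrm{id}]\).

Setting all parameters equal to \(1/2\) turns a simplex of \(\cK\) into a singular simplex of \(\Delta^q(\R)\). This maps \(H_q(\cK, \partial\cK)\) to the local homology of \(\Delta^q(\R)\) at any interior point of the topological simplex, and sends \([\mathrm{id}]\) to a generator. So the class of a relative cycle is its topological degree at such a point.

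As the faces of \(\beta\) vanish, \(\phi \mapsto \phi^*\beta\) is a chain map \(C_*(\cK, \partial\cK) \to A_*\) of unnormalized complexes, sending \(\mathrm{id}\) to \(\beta\). It therefore suffices to find a relative cycle of degree \(\pm 1\) whose simplices all satisfy the condition in \eqref{eq:kill}.

\medskip
\emph{Step 3: the simplices.} Define \(\gamma \colon \square^q \to \Delta^q\) by
\[\gamma(u) = \big(1 - u_1, \; u_1(1 - u_2), \; \dots, \; u_1 \cdots u_{q-1}(1 - u_q), \; u_1 \cdots u_q\big).\]
On each stratum, \(\gamma\) forgets the coordinates following the first zero, and then embeds the result as an open subscheme of a face. So \(\gamma\) is admissible. It sends each facet into a facet, and maps \((0,1)^q\) diffeomorphically onto the interior of the topological simplex.

The group \(\{\pm 1\}^q\) acts on \(\square^q\) and \(V^q\) by the reflections \(u_i \mapsto 1 - u_i\), and on \(\R^q\) by signs. Let \(W'\) be the union of the translates of \(\gamma^{-1}(W)\). It is constructible and good in \(X \times \square^q\), hence also good for the coarser orbit stratification of \(\A^q\). Proposition \ref{prop:toric} gives a smooth \(\Sigma\) and a closed good \(W'' \subset X \times P_\Sigma\) containing \(\pi^{-1}(W')\).

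The translates of \(\Sigma\) form a complete simplicial fan in \(\R^q\). Totally order its rays. For a cone \(\tau\) of this fan with primitive generators \(v_1 < \dots < v_k\), define \(\phi_\tau \colon V^q \times \A^k \to \square^q\) by
\[\phi_\tau(c, s)_i = \begin{cases} c_i \prod_j s_j^{v_{j,i}} & \text{if } v_{j,i} \geq 0 \text{ for all } j, \\[2pt] 1 - (1 - c_i) \prod_j s_j^{-v_{j,i}} & \text{if } v_{j,i} \leq 0 \text{ for all } j. \end{cases}\]
The two formulas agree when both apply. Let \(\sum_\psi \sgn(\psi)\, \psi\) be the standard triangulation of the unit cube by \(q!\) affine linear simplices \(\psi \colon \Delta^q \to \A^q\). Its boundary is the signed sum of the standard triangulations of the facets. Put
\[z = \sum_{\dim \tau = q} \; \sum_\psi \sgn \det(v_1, \dots, v_q) \, \sgn(\psi) \cdot \gamma \circ \phi_\tau \circ (\mathrm{id} \times \psi).\]

For fixed \(s\), the coordinate \(\phi_\tau(c, s)_i\) is either a nonconstant affine function of \(c_i\), or the constant \(0\) or \(1\). So the simplices of \(z\) are admissible, by Lemma \ref{lemm:adm} (3).

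To check \eqref{eq:kill}, write \(\tau = \epsilon\sigma\) with \(\sigma \in \Sigma\) and \(\epsilon \in \{\pm 1\}^q\). Let \(\iota_\sigma \colon \A^q \to P_\Sigma\) be the chart of \(\sigma\), with coordinates ordered as the generators of \(\tau\). Using the torus action, define
\[\mu \colon V^q \times \Delta^q \to P_\Sigma, \qquad \mu(c, t) = \epsilon(c) \cdot \iota_\sigma(\psi(t)).\]
Orbit maps are flat onto orbits, so \(\mu\) is admissible by Lemma \ref{lemm:adm} (3). We have \(\phi_\tau \circ (\mathrm{id} \times \psi) = \epsilon \circ \pi \circ \mu\), and \(W'\) is \(\epsilon\)-invariant. So the preimage of \(W\) under the corresponding simplex of \(z\) lies in the closed good subset \(\mu^{-1}(W'')\).

\medskip
\emph{Step 4: \(z\) is a relative cycle of degree \(\pm 1\).} The restriction of \(\phi_\tau\) to \(s_j = 0\) lands in a facet of \(\square^q\), since \(v_j \neq 0\). So it contributes simplices of \(\partial\cK\). The restriction to \(s_j = 1\) is \(\phi_{\tau'}\), where \(\tau'\) is the facet of \(\tau\) omitting \(v_j\). Each \(\tau'\) is a facet of exactly two maximal cones, which induce opposite orientations on it. These terms cancel, so \(z\) is a relative cycle.

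Let \(\theta \colon \R^q \to (0,1)^q\) be the homeomorphism given in each coordinate by \(\frac12 e^{-w}\) for \(w \geq 0\), and by \(1 - \frac12 e^{w}\) for \(w \leq 0\). For \(c = (\frac12, \dots, \frac12)\) and \(\lambda_j \geq 0\), we have
\[\phi_\tau\big(c, (e^{-\lambda_1}, \dots, e^{-\lambda_q})\big) = \theta\big(\textstyle\sum_j \lambda_j v_j\big).\]
The maximal cones tile \(\R^q\). So a general interior point of the topological simplex has exactly one preimage among the simplices of \(z\), and that simplex is a local homeomorphism there. Thus \(z\) has degree \(\pm 1\).
\end{proof}

\section{Tower Computation B}\label{comp-B}
In this section, we show that \(Q_n E(X)\) vanishes for \(E \in \sh(X)_{\leq n}\), and deduce Theorem \ref{main}. We first do so for the variant with generic parameters,
\[\tQ_n \cF(X) = \colim_r Q_{n+r} \cF(X \times V^r) = \colim_r \Big| \colim_{W \text{ closed, good}} \cF(S_{r,\bullet} - W) \Big|.\]

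\subsection{Removing arbitrary subsets}
To apply Theorem \ref{thm:A}, we must make sense of \(\cF(S - W)\) when \(W\) is not closed.

\begin{construction}
Give \(\mathrm{Pair}_X\) the topology generated by two kinds of covers of \((S, W)\):
\begin{enumerate}[(i)]
\item Nisnevich covers of \(S\), equipped with the preimages of \(W\);
\item the single morphisms \((S - C, W - C) \to (S, W)\), for \(C \subset W\) closed in \(S\).
\end{enumerate}
Both kinds are stable under base change. So a presheaf of spectra is a sheaf exactly when it satisfies Nisnevich excision and inverts the morphisms in (ii).

For a presheaf of spectra \(\cF\) on \(\sm_X\), let \(\cF\langle S, W \rangle\) denote the sheafification of \((S, W) \mapsto \cF(S)\). All generating covers are \'etale and carry the induced subsets. Hence \(\cF\langle S, W \rangle\) may also be computed by sheafifying on the \emph{small site} of \((S, W)\), that is, on the \'etale \(S\)-schemes with the topology generated by (i) and (ii).
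\end{construction}

\begin{lemma}\label{lemm:supp}
\leavevmode
\begin{enumerate}
\item The functor \(\cF \mapsto \cF\langle S, W \rangle\) preserves colimits and inverts Nisnevich-local equivalences.
\item If \(\cF\) is a Nisnevich sheaf and \(W\) is closed, then \(\cF\langle S, W \rangle \simeq \cF(S - W)\), naturally in the pair.
\item If \(W\) is a directed union of constructible sets \(W_\alpha\), then \(\cF\langle S, W \rangle \simeq \colim_\alpha \cF\langle S, W_\alpha \rangle\).
\end{enumerate}
\end{lemma}

\begin{proof}
The topology refines the Nisnevich topology. The sheaf condition involves only finite limits, so sheaves of spectra are closed under colimits. This gives (1). For (2), we have \(\cF\langle S, W \rangle \simeq \cF\langle S - W, \varnothing \rangle\), and the small site of the latter pair is the small Nisnevich site.

For (3), let \(\cF_\alpha\) be the sheafification on the small site of \((S, W_\alpha)\). The map \(\cF \to \colim \cF_\alpha\) is a local equivalence on the small site of \((S, W)\), so it suffices to see that its target is a sheaf there. Let \(U \to S\) be \'etale, and let \(C \subset U\) be closed and lie over \(W\). The image of \(C\) is constructible, so it lies in some \(W_\alpha\) by compactness of the constructible topology. Thus the colimit inverts \(U - C \to U\).
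\end{proof}

Let \(\cG \subset S_{r,q}\) be the set of all good points. It is the directed union of the constructible good subsets, since the closure of a good point within its stratum is good. Define
\[\Psi_n \cF = \colim_r \big| \cF\langle S_{r,\bullet}, \cG \rangle \big|.\]

\begin{proposition}[Consequences of subdivision]\label{prop:conseq}
Let \(\cF\) be a Nisnevich sheaf of spectra on \(\sm_X\).
\begin{enumerate}
\item \(\tQ_n \cF(X) \simeq \Psi_n \cF\).
\item For an open embedding \(j \colon U \to X\) and a Nisnevich sheaf \(\cF'\) on \(\sm_U\), restriction is an equivalence \(\tQ_n (j_* \cF')(X) \to \tQ_n \cF'(U)\).
\item There is a fibre sequence \(\tQ_n(\Omega_\T^l \cF)(X) \to \tQ_n \cF(\A^l_X) \to \tQ_n \cF(\A^l_X - 0)\).
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is Theorem \ref{thm:A} combined with Lemma \ref{lemm:supp}.

For (2), apply Theorem \ref{thm:A} over \(X\) to \((S, W) \mapsto \cF'\langle S_U, W_U \rangle\), and over \(U\) to \(\cF'\langle -, - \rangle\). Both sides may then be computed with constructible supports. They now agree levelwise, since a constructible good subset over \(U\) is also one over \(X\).

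For (3), apply (2) to \(\A^l_X - 0 \subset \A^l_X\). The fibre of the second map is then \(\tQ_n \cF_0(\A^l_X)\), where \(\cF_0\) denotes sections of \(\cF\) supported over the zero section. Write \(S = S_{r,q}\). If \(W \subset S \times \A^l\) is closed and good, then so is \(W_0 = W \cap (S \times 0)\). Zariski excision gives equivalences
\[\cF_0(S \times \A^l - W) \xleftarrow{\ \sim\ } \cF_0(S \times \A^l - W_0) \xrightarrow{\ \sim\ } \cF_0\big((S - W_0) \times \A^l\big) = \Omega_\T^l \cF(S - W_0).\]
The subsets \(W_0\) that occur are exactly the closed good subsets of \(S\). Taking colimits finishes the proof.
\end{proof}

\subsection{Generic translation}

\begin{lemma}[Translation]\label{lemm:trans}
Let \(Y \in \sm_X\), and let \(Z \subset \A^e_Y\) be closed. Suppose that \(\delta(x) + \dim Z_y \leq n + e\) for every \(y \in Y\), lying over \(x \in X\), with \(Z_y \neq \varnothing\). Put \(D = \A^e_Y - Z\). Then the projection \(p \colon D \to Y\) induces an equivalence \(\Psi_n h(D) \to \Psi_n h(Y)\).
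\end{lemma}

\begin{proof}
Write \(S = S_{r,q}\) and \(S' = S_{r+e,q}\). Let \(\mathrm{pr} \colon S' \to S\) be the projection, and let \(b \colon S' \to V^e \subset \A^e\) be the new parameters. Take \(\lambda \in \mathcal{O}(\Delta^q)\), an \'etale \(U \to S\), and an \(X\)-morphism \((y, s) \colon U \to D \subset Y \times \A^e\). Consider
\begin{equation}\label{eq:homotopy}
\big(y, (1 - \lambda)s + \lambda b\big) \colon U \times V^e \to Y \times \A^e.
\end{equation}

We claim that the preimage \(C\) of \(Z\) lies over \(\cG \subset S'\). Let \(u' \in C\) lie over \(u \in U\), over \(x \in X\), and over an open face of \(\Delta^q\) of dimension \(m\). Then \(\lambda(u) \neq 0\), since \((y, s)\) avoids \(Z\). So on the fibre over \(u\), the morphism \eqref{eq:homotopy} is an open embedding \(V^e_{\kappa(u)} \to \A^e_{\kappa(u)}\). Hence
\[\delta(u') \leq \delta(u) + \dim Z_{y(u)} \leq \delta(x) + r + m + \dim Z_{y(u)} \leq n + (r + e + m),\]
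proving the claim.

The complement of \(C\) is therefore a cover in the small site of \((S', \cG)\), and \eqref{eq:homotopy} defines a section over \(U \times V^e\) of the sheaf of sets associated to \(D\). This is natural in \(U\). Passing to suspension spectra and sheafifying, we obtain
\[H_\lambda \colon h(D)\langle S, \cG \rangle \to h(D)\langle S', \cG \rangle.\]
The same estimate, applied to \(y \mapsto (y, b)\), gives a map \(\sigma \colon h(Y)\langle S, \cG \rangle \to h(D)\langle S', \cG \rangle\). For a simplicial operator \(\alpha\), the identities
\[H_0 = \mathrm{pr}^*, \qquad H_1 = \sigma p, \qquad p\sigma = \mathrm{pr}^*, \qquad \alpha^* H_\lambda = H_{\alpha^*\lambda}\, \alpha^*, \qquad \alpha^*\sigma = \sigma\alpha^*\]
hold for the sheaves of sets, and hence on homotopy groups.

Let \(\lambda\) run over the maps \(\Delta^q \to \Delta^1 = \A^1\) induced by the simplices of \(\Delta[1]\). On each \(\pi_t\), the \(H_\lambda\) then form a simplicial homotopy from \(\mathrm{pr}^*\) to \(\sigma p\). In the colimit over \(r\), the map \(p\) is thus a quasi-isomorphism on each \(\pi_t\).
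\end{proof}

\begin{corollary}\label{cor:S1}
If \(U \subset X\) is open and \(Z \subset \A^e_U\) is closed with \(\delta(Z) \leq n + e\), then \(\tQ_n\big(L\, h^Z(\A^e_U)\big)(X) \simeq 0\).
\end{corollary}

\begin{proof}
By Lemma \ref{lemm:supp}, \(\Psi_n\) preserves colimits and inverts Nisnevich-local equivalences. By Lemma \ref{lemm:trans} with \(Z = \varnothing\), it inverts each \(h(\A^1_Y) \to h(Y)\). So it inverts \(\cF \to L\cF\) for every \(\cF\). By Proposition \ref{prop:conseq} (1), the spectrum in question is thus \(\Psi_n h^Z(\A^e_U)\). This vanishes by Lemma \ref{lemm:trans} with \(Y = U\).
\end{proof}

\begin{proposition}[Generic vanishing]\label{prop:van}
If \(E \in \sh(X)_{\leq n}\), then \(\tQ_n E(X) \simeq 0\).
\end{proposition}

\begin{proof}
The functor \(\tQ_n\) preserves colimits. So we may assume that \(E = \T^{\otimes -e} \otimes M_X^Z(\A^d_U)\), with \(\delta(Z) \leq n + d - e\). By \eqref{eq:stab}, it suffices to treat \(\Omega_\T^l \cF\), where
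\[\cF = L\, h^{Z \times 0}(\A^{d+k}_U), \qquad l = k + e.\]
Let \(X'\) be \(\A^l_X\) or \(\A^l_X - 0\). The restriction of \(\cF\) to \(\sm_{X'}\) has the same form, with \(Z\) replaced by \(Z' = Z \times_X X'\), and
\[\delta(Z') \leq \delta(Z) + l \leq n + (d + k).\]
So \(\tQ_n \cF(X') \simeq 0\), by Corollary \ref{cor:S1} applied over \(X'\). We conclude by Proposition \ref{prop:conseq} (3).
\end{proof}

\subsection{Removing the parameters}
The scheme \(V\) has no \(\Z\)-points, so we specialize the parameters along transfers.

\begin{construction}[Transfers]
Let \(f \in \Z[a]\) be monic of positive degree. Its zero scheme \(C_f\) is finite over \(\Z\), hence closed in \(\mathbb{P}^1\). Let \(S \in \sm_X\), and let \(D \subset \A^1_S\) be an open subscheme containing \(C = S \times C_f\). Consider
\[\T \otimes M_X(S) \to M_X^C(\mathbb{P}^1_S) \xleftarrow{\ \sim\ } M_X^C(D) \xrightarrow{(f, \mathrm{id})} M_X^{0 \times D}(\A^1 \times D) \simeq \T \otimes M_X(D).\]
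This defines \(\tau_f \colon M_X(S) \to M_X(D)\), naturally in \((S, D)\). Its composite with the projection to \(S\) is multiplication by an endomorphism \(e_f\) of the unit.

Linear interpolation shows that \(e_f\) depends only on \(\deg f\). We write it as \(e_{\deg f}\), and note that \(e_1\) is invertible. Moreover,
\begin{equation}\label{eq:degree}
e_{2k+1} = e_{2k} + e_1.
\end{equation}
Indeed, for \(f = a^{2k}(a+1)\) the scheme \(C_f\) has two disjoint components, so \(e_f\) is a sum of two local terms. The factor \(a + 1\) takes the value \(1\) at \(a = 0\), and \(a^{2k}\) takes the value \(1\) at \(a = -1\). Near these points they are linearly homotopic to \(1\) through units, so the two terms are \(e_{2k}\) and \(e_1\). Compare \cite[Appendix B]{EHKSY}.
\end{construction}

\begin{proposition}[Specialization]\label{prop:inj}
For any \(E \in \sh(X)\), the map \(Q_n E(X) \to \tQ_n E(X)\) is injective on homotopy groups.
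\end{proposition}

\begin{proof}
It suffices to treat \(Q_n E(X) \to Q_{n+1} E(X \times V)\). Let \(g \in \Z[a]\) be monic and divisible by \(a(a-1)\). Let \(\mathcal{P}_g\) be the set of polynomials \(1 + g g'\), with \(g'\) monic. For \(f \in \mathcal{P}_g\), we have \(C_f \subset V\). Given a closed good \(W \subset S_{1,q}\), let \(W_f \subset X \times \Delta^q\) be the image of \(W \cap (X \times C_f \times \Delta^q)\). It is closed, as \(C_f\) is finite over \(\Z\).

Call \(W\) \emph{\(g\)-transverse} if \(W_f\) is good for all \(f \in \mathcal{P}_g\). This condition is stable under unions, under simplicial operators, and under replacing \(g\) by a multiple. It holds for pullbacks of good subsets of \(X \times \Delta^q\). Using only the \(g\)-transverse supports thus gives a factorization
\[Q_n E(X) \to Q^g \to Q_{n+1} E(X \times V).\]

Every closed good \(W\) is \(g\)-transverse for some \(g\). To see this, consider the finitely many generic points of the sets \(W \cap (X \times V \times F)\), for \(F\) a face. For each of them, choose a closed point of \(\A^1_\Z\) which specializes its image, and let \(g\) vanish at all these closed points. Then no \(f \in \mathcal{P}_g\) vanishes at any of the generic points. Hence
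\[\delta\big(W_f \cap (X \times F)\big) \leq \delta\big(W \cap (X \times V \times F)\big) - 1 \leq n + \dim F.\]
So \(Q_{n+1} E(X \times V)\) is the filtered colimit of the \(Q^g\).

For \(f \in \mathcal{P}_g\), apply the transfer with \(S = X \times \Delta^q - W_f\) and \(D = (S \times V) - W\). We get maps
\[E(S_{1,q} - W) \to E(D) \xrightarrow{\ \tau_f^*\ } E(X \times \Delta^q - W_f),\]
natural in \(q\) and \(W\), and hence a map \(Q^g \to Q_n E(X)\). Its restriction to \(Q_n E(X)\) is multiplication by \(e_{\deg f}\). The set \(\mathcal{P}_g\) contains polynomials of all large degrees, so \eqref{eq:degree} shows that \(Q_n E(X) \to Q^g\) is split injective. Passing to the colimit over \(g\) proves the claim.
\end{proof}

\begin{theorem}[Equivalence B]\label{thm:B}
If \(E \in \sh(X)_{\leq n}\), then \(N_n E(X) \to E(X)\) is an equivalence.
\end{theorem}

\begin{proof}
Propositions \ref{prop:van} and \ref{prop:inj} give \(Q_n E(X) \simeq 0\). Now use \eqref{eq:NQ}.
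\end{proof}

\subsection{Compatibility with the six functors}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{eq:easy} and Theorem \ref{thm:B}, both maps in
\[N_n E(X) \longleftarrow N_n(\fil_n^\delta E)(X) \longrightarrow (\fil_n^\delta E)(X)\]
are equivalences. This proves (1), and with it \eqref{eq:quot}.

We next show that \(j_*\) preserves \(\sh_{\leq n}\) for an open embedding \(j \colon U \to X\). Let \(E' \in \sh(U)_{\leq n}\). Take \(m \in \Z\), and \(S \in \sm_X\) of relative dimension \(d\). Put \(n' = n + m + d\), and let \(E''\) be the pullback of \(\T^{\otimes -m} \otimes E'\) to \(S_U\), so that \(E'' \in \sh(S_U)_{\leq n'}\). Write \(j_S \colon S_U \to S\) for the inclusion. Lemma \ref{lemm:formal} (3), smooth base change and \eqref{eq:quot} give
\[\map\big(\T^{\otimes m} \otimes M_X(S), \; j_* E'/\fil_n^\delta j_* E'\big) \simeq Q_{n'}(j_{S*} E'')(S).\]
By Proposition \ref{prop:inj}, the homotopy groups of the right side inject into those of \(\tQ_{n'}(j_{S*} E'')(S)\). The latter is \(\tQ_{n'} E''(S_U)\) by Proposition \ref{prop:conseq} (2), which vanishes by Proposition \ref{prop:van}. Thus \(j_* E' \in \sh(X)_{\leq n}\).

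For (3), factor \(f\) as an open embedding followed by a proper morphism \(p\), by Nagata compactification. Since \(p_* \simeq p_!\), Lemma \ref{lemm:formal} (2) shows that \(f_*\) preserves \(\sh_{\leq n}\). If \(f\) is quasi-finite, then \(f^*\) preserves \(\sh_{\leq n}\) too. So \(f_*\) also preserves the right orthogonals, and commutes with \(\fil_n^\delta\).

For (2), note that \(f^!\) preserves the right orthogonals, since \(f_!\) preserves \(\sh_{\leq n}\). It remains to show that \(f^!\) preserves \(\sh_{\leq n}\). By Mayer-Vietoris and Lemma \ref{lemm:formal} (2), membership in \(\sh(Y)_{\leq n}\) can be checked on an open cover. So we may assume that \(f\) is a closed embedding \(i\) followed by a projection \(p \colon \A^d_U \to X\), with \(U \subset X\) open. The functor \(p^! \simeq \T^{\otimes d} \otimes p^*\) preserves \(\sh_{\leq n}\) by Lemma \ref{lemm:formal}. If \(j\) is the open complement of \(i\), then there is a fibre sequence
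\[i^! \to i^* \to i^* j_* j^*.\]
Its last two terms preserve \(\sh_{\leq n}\), so \(i^!\) does as well.

Finally, (4) follows from (1) and (2), on applying \(i_* i^! \to \mathrm{id} \to j_* j^*\) to \(\fil_n^\delta E\) and taking sections.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dual}]
By Lemma \ref{lemm:formal} (5) and (2), \(f^*\) sends \(\sh(k)^\eff(j)\) into \(\sh(Y)_{\leq d-j}\). By Theorem \ref{main} (3), \(f_*\) sends this into \(\sh(k)_{\leq d-j} = \sh(k)^\eff(j-d)\). For smooth \(Y\), we have \(f_* f^* \simeq \underline{\mathrm{Hom}}(M_k(Y), -)\).
\end{proof}

\begin{remark}[The hypothesis on \(\delta\)]
It is not enough for \(\delta\) to be non-increasing under specialization. Take \(X = \A^1_\mathbb{Q}\) and \(\delta = 0\), and let \(i\) be the inclusion of the origin. Then \(\one_X \in \sh(X)_{\leq 0}\), while \(i^! \one_X \simeq \T^{\otimes -1}\) is not effective. So Theorem \ref{main} (2) fails for this \(\delta\).
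\end{remark}

\begin{thebibliography}{99}
\bibitem{Abh} S. Abhyankar. On the valuations centered in a local domain. \emph{Amer. J. Math.} 78 (1956), 321--348.
\bibitem{Ayo} J. Ayoub. Les six op\'erations de Grothendieck et le formalisme des cycles \'evanescents dans le monde motivique I, II. \emph{Ast\'erisque} 314, 315 (2007).
\bibitem{BEM} T. Bachmann, E. Elmanto, and M. Morrow. \(\A^1\)-invariant motivic cohomology of schemes. arXiv:2508.09915.
\bibitem{Blo} S. Bloch. Algebraic cycles and higher \(K\)-theory. \emph{Adv. Math.} 61 (1986), 267--304.
\bibitem{BloMov} S. Bloch. The moving lemma for higher Chow groups. \emph{J. Algebraic Geom.} 3 (1994), 537--568.
\bibitem{BD} M. Bondarko and F. D\'eglise. Dimensional homotopy t-structures in motivic homotopy theory. \emph{Adv. Math.} 311 (2017), 91--189.
\bibitem{DFJ} F. D\'eglise, N. Feld, and F. Jin. Moving lemmas and the homotopy coniveau tower. arXiv:2303.15906.
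\bibitem{EHKSY} E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, and M. Yakerson. Motivic infinite loop spaces. \emph{Camb. J. Math.} 9 (2021), 431--549.
\bibitem{FrSp} M. Frankland and M. Spitzweck. Towards the dual motivic Steenrod algebra in positive characteristic. arXiv:1711.05230.
\bibitem{Ful} W. Fulton. \emph{Introduction to Toric Varieties}. Princeton University Press, 1993.
\bibitem{Hoy} M. Hoyois. A quadratic refinement of the Grothendieck-Lefschetz-Verdier trace formula. \emph{Algebr. Geom. Topol.} 14 (2014), 3603--3658.
\bibitem{Jin} F. Jin. Algebraic \(G\)-theory in motivic homotopy categories. arXiv:1806.03927.
\bibitem{LevLoc} M. Levine. Techniques of localization in the theory of algebraic cycles. \emph{J. Algebraic Geom.} 10 (2001), 299--363.
\bibitem{LevChow} M. Levine. Chow's moving lemma and the homotopy coniveau tower. \emph{\(K\)-Theory} 37 (2006), 129--209.
\bibitem{LevHC} M. Levine. The homotopy coniveau tower. \emph{J. Topol.} 1 (2008), 217--267.
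\bibitem{Mat} H. Matsumura. \emph{Commutative Ring Theory}. Cambridge University Press, 1986.
\bibitem{Rob} M. Robalo. \(K\)-theory and the bridge from motives to noncommutative motives. \emph{Adv. Math.} 269 (2015), 399--550.
\bibitem{Spi} M. Spitzweck. A commutative \(\mathbb{P}^1\)-spectrum representing motivic cohomology over Dedekind domains. \emph{M\'em. Soc. Math. Fr.} 157 (2018).
\bibitem{Tay} S. G. Taylor. Motivic Borel-Moore homology is Borel-Moore motivic homology. arXiv:2611.19346.
\bibitem{Tev} J. Tevelev. Compactifications of subvarieties of tori. \emph{Amer. J. Math.} 129 (2007), 1087--1104.
\bibitem{VSli} V. Voevodsky. Open problems in the motivic stable homotopy theory, I. In \emph{Motives, Polylogarithms and Hodge Theory, Part I}, International Press, 2002, 3--34.
\end{thebibliography}
\end{document}
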